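\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{definitionalph}[theoremalph]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}\def\rn{\mathbb R^n}\def\A{\mathcal A_k}\def\LL{\mathcal L}
\def\D{\mathcal D}\def\T{\mathcal T}\def\SS{\mathcal S}\def\HH{\mathcal H}
\def\m{\mathsf m}\def\MM{\mathsf M}\def\Fr{\mathcal M}\def\one{\mathbf 1}
\def\supp{\operatorname{supp}}\def\dist{\operatorname{dist}}

\title[Canceling operators and Frostman measures]{Sobolev inequalities for canceling operators and Frostman measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

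\begin{document}

\begin{abstract}
Sobolev inequalities for homogeneous elliptic canceling operators are studied in rearrangement-invariant spaces, with a target norm taken with respect to an arbitrary Frostman measure. They are reduced to one-dimensional Hardy type inequalities, down to the critical dimension of the measure. In that dimension cancellation no longer suffices, and it is replaced by algebraic conditions which are sharp apart from one borderline case. The answer is complete for first-order operators and in the plane. In particular, the Meyers--Ziemer trace inequality holds for the symmetric gradient and for every $\mathbb C$-elliptic operator. A by-product is a proof of the conjectured sharp lower bound for the dimension of measures subject to a linear differential constraint.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with Sobolev inequalities in which the gradient is replaced by an elliptic operator $\A(D)$ of order $k$, and the Lebesgue measure on the left-hand side by a possibly singular measure.

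Breit, Cianchi and Spector \cite{BCS} proved that, if $\A(D)$ is elliptic and canceling in the sense of Van Schaftingen \cite{VS} and $k<n$, then the inequality $\|u\|_{Y(\rn)}\le c\|\A(D)u\|_{X(\rn)}$ holds for the same rearrangement-invariant norms as its counterpart for $\nabla^k$. Both are equivalent to a Hardy type inequality. For $\nabla^k$ a more general principle is available. Let $0\le h<k$ and $\alpha=k-h<n$, and let $\Fr_d$ be the class of Borel measures $\mu$ on $\rn$ such that
\[
\mu(B_r(x))\le r^d\qquad\text{for $x\in\rn$ and $r>0$.}
\]
Cianchi, Pick and Slav\'ikov\'a \cite{CPS}, working on bounded domains, reduced the bounds for $\|\nabla^hu\|_{Y(\mu)}$ to a single Hardy type inequality for every $d\in[n-\alpha,n]$. We ask for which operators the same is true of
\begin{equation}\label{intro1}
\|\nabla^hu\|_{Y(\mu)}\le c\|\A(D)u\|_{X(\rn)},\qquad\mu\in\Fr_d .
\end{equation}

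The difficulty lies in the critical dimension $d=n-\alpha$. Its basic instance is
\begin{equation}\label{MZ}
\int_{\rn}|\nabla^{k-1}u|\,d\mu\le c\int_{\rn}|\A(D)u|\,dx,\qquad\mu\in\Fr_{n-1}.
\end{equation}
For the gradient this is the theorem of Meyers and Ziemer \cite{MZ}, which relies on the coarea formula. Gmeineder, Rai\c t\u a and Van Schaftingen \cite{GRV} proved the analogue of \eqref{MZ} for $d>n-1$ and all elliptic canceling operators; see \cite{CM} for the symmetric gradient in the same range. They showed that \eqref{MZ} requires a stronger cancellation, proved it for $\mathbb C$-elliptic operators when $\mu$ is the area of a hyperplane, and left general measures open. As far as we know, \eqref{MZ} has remained open even for the symmetric gradient. For Riesz potentials of divergence-free fields, a trace inequality in the critical dimension is due to Rai\c t\u a, Spector and Stolyarov \cite{RSS}.

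Our answer depends on an integer $\kappa$, the largest dimension of a subspace on which the symbol fails to be canceling. Theorem \ref{main} states that \eqref{intro1} is equivalent to a Hardy type inequality in each of the following cases:
\begin{itemize}
\item $d>n-\alpha$ and $\kappa<n$;
\item $d=n-\alpha$ and $\kappa<\alpha$;
\item $d=n-\alpha$, $\alpha$ is odd, and a transversality condition holds.
\end{itemize}
The main theorem of \cite{BCS} corresponds to $d=n$ and $h=0$. The equivalence fails if $\kappa=n$, and also if $d=n-\alpha$ and $\kappa>\alpha$. The third case yields \eqref{MZ} for all $\mathbb C$-elliptic operators, and characterizes its validity if $k=1$ or $n=2$. The case $d=n-\alpha$, $\kappa=\alpha$ is not settled in full; see Remark \ref{open}.

The second case rests on a reverse H\"older inequality for nonnegative functions with spectrum near an algebraic cone (Theorem \ref{RH}). That inequality also proves Conjecture 1.6 of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR} on the dimension of measures solving a linear system. The conjecture was also posed by Rai\c t\u a, and by Ayoush and Wojciechowski. It was known for first-order systems and second-order scalar operators \cite{ADHR,AR}; further partial results are in \cite{Ay,St2}.

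Several ideas are borrowed. The use of increments of the $L^1$ norm across scales, to reduce matters to positive measures, comes from Ayoush, Stolyarov and Wojciechowski \cite{ASW} and Stolyarov \cite{St1,St2}. The $L^1$ estimate needed for $d>n-\alpha$ can also be derived from \cite{St1}. The iteration in Section \ref{S:RH} is akin to Guth's proof of the multilinear Kakeya inequality \cite{Gu}. Lemma \ref{NC} is a quantitative stopping-time version of the strong constancy lemma of \cite{ADHR}, which goes back to Allard and to De Philippis and Rindler. The stopping times follow the corona constructions of David, Semmes and Tolsa. The passage from $L^1$ to general norms follows \cite{Bo,BCS,KeP,CPS}.

\section{Background}

Constants, including those implicit in $\lesssim$ and $\approx$, may depend on the dimensions, the exponents, and the operator or kernel at hand. Subscripts indicate further dependence. Balls are closed, $\one_E$ is the characteristic function of $E$, and $\pi_V$ is the orthogonal projection onto $V$.

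We refer to \cite{BS} and \cite[Section 2]{BCS} for rearrangement-invariant function norms $\|\cdot\|_{X(0,\infty)}$, their associate norms, and Hardy's lemma. If $v^*_\mu$ is the decreasing rearrangement of $|v|$ with respect to $\mu$, we set $\|v\|_{Y(\mu)}=\|v_\mu^*\|_{Y(0,\infty)}$.

Let $V^{\A}_hX$ be the space of all $u\in W^{h,1}_{\rm loc}(\rn,\R^\ell)$ such that $\A(D)u\in X(\rn,\R^m)$ and the mean of $|\nabla^hu|$ over $B_{2R}\setminus B_R$ tends to $0$ as $R\to\infty$. It contains the space $V_\circ^{\A}X$ of \cite{BCS}. Given standard mollifiers $\rho_i$, the function $|\nabla^hu|$ is defined everywhere as $\liminf_i|\rho_i*\nabla^hu|$. This is its usual value at Lebesgue points.

A \emph{standard weight} on $\R^i$, $i\le n$, is a probability density $w\approx(1+|x|)^{-2n-1}$ with $\supp\widehat w\subset B_1$. One is obtained by convolving $(1+|x|)^{-2n-1}$ with a nonnegative band-limited Schwartz function. We write $w_a=a^{-i}w(\cdot/a)$, and note that $w_a*w_b\lesssim w_b$ if $a\le b$.

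Two results from the literature are crucial.

\begin{theoremalph}[{\bf Kurdyka--Parusi\'nski} \cite{KP}]\label{KP}
There exists $M=M(n)$ such that each semialgebraic set $S\subset\rn\times\R^i$ is a finite union of sets $S'$ with the following property. For every $t\in\R^i$, any two points $\xi,\zeta$ of the fiber $S'_t$ are joined in $S'_t$ by an arc of length at most $M|\xi-\zeta|$.
\end{theoremalph}

\begin{theoremalph}[{\bf Orponen} \cite{Or}, {\bf David} \cite{Da}]\label{OD}
Let $1\le d<n$ be an integer, $c_0>0$, and $E\subset\rn$ a closed set. Assume that, for all $x\in E$ and $r>0$,
\[
\HH^d(E\cap B_r(x))\le r^d/c_0,\qquad \HH^d(\pi_V(E\cap B_r(x)))\ge c_0r^d,
\]
the latter for all $V$ in some ball of radius $c_0$ in the Grassmannian of $d$-planes. Let $K$ be odd, smooth outside the origin and homogeneous of degree $-d$, and let $K_*$ be the associated maximal singular integral. Then
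\[
\int_EK_*(f\nu)^2\,d\HH^d\le c_{c_0}\int|f|^2\,d\nu\qquad\text{for $\nu\in\Fr_d$ and $f\in L^2(\nu)$.}
\]
\end{theoremalph}

Indeed, $E$ has big pieces of Lipschitz graphs by \cite{Or}, and the estimate on such sets is in \cite[Part III]{Da}.

\section{Sobolev trace inequalities for elliptic operators}

Let $\LL(D)$ be a homogeneous operator with constant coefficients acting on $\R^m$-valued functions. For a unit vector $e\in\R^m$, set
\[
p_e(\xi)=|\LL(\xi)e|^2,\qquad Z_e=\{\xi\in\rn:p_e(\xi)=0\}.
\]

\begin{definitionalph}[{\bf Index and transversality}]
The \emph{index} $\kappa$ of $\LL(D)$ is the largest dimension of a linear subspace contained in some $Z_e$. The operator is \emph{$d$-transversal} if for each $e$ there is a $d$-dimensional subspace $V$ with $V\cap Z_e=\{0\}$.
\end{definitionalph}

Transversality is the condition $\Lambda^d=\{0\}$ of \cite{ADHR}, and implies $\kappa\le n-d$. We assume $\kappa\ge1$, since otherwise $\LL(D)$ is elliptic.

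A homogeneous operator $\A(D)$ from $\R^\ell$ to $\R^m$ is elliptic if $\A(\xi)$ is injective for $\xi\in\rn\setminus\{0\}$. It is $\mathbb C$-elliptic if the same holds on $\mathbb C^\ell$ for $\xi\in\mathbb C^n\setminus\{0\}$. If it is elliptic, there is an $\LL(D)$ with $\ker\LL(\xi)=\A(\xi)[\R^\ell]$ for $\xi\ne0$ \cite[Proposition 4.2]{VS}. Index and transversality of $\A(D)$ are those of $\LL(D)$. Thus $\A(D)$ is canceling if and only if $\kappa<n$, and strongly canceling in the sense of \cite{GRV} if and only if $\kappa=1$.

\begin{theorem}[{\bf Reduction principle for Frostman measures}]\label{main}
Let $\A(D)$ be elliptic, $0\le h<k$, $\alpha=k-h<n$ and $n-\alpha\le d\le n$. Assume one of the following:
\begin{itemize}
\item[(a)] $d>n-\alpha$ and $\kappa<n$;
\item[(b)] $d=n-\alpha$ and $\kappa<\alpha$;
\item[(c)] $d=n-\alpha$, $\alpha$ is odd, and $\A(D)$ is $d$-transversal.
\end{itemize}
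Then, for all rearrangement-invariant function norms $\|\cdot\|_{X(0,\infty)}$ and $\|\cdot\|_{Y(0,\infty)}$, the following statements are equivalent.
\begin{itemize}
\item[(i)] There is $c_1$ such that $\|\nabla^hu\|_{Y(\mu)}\le c_1\|\A(D)u\|_{X(\rn)}$ for all $\mu\in\Fr_d$ and $u\in V^{\A}_hX$.
\item[(ii)] There is $c_2$ such that $\|\nabla^hu\|_{Y(\mu)}\le c_2\|\nabla^ku\|_{X(\rn)}$ for all $\mu\in\Fr_d$ and $u\in V^{\nabla^k}_hX$.
\item[(iii)] There is $c_3$ such that, for all nonnegative $f\in X(0,\infty)$,
\[
\bigg\|\int_{s^{n/d}}^\infty r^{-1+\frac\alpha n}f(r)\,dr\bigg\|_{Y(0,\infty)}\le c_3\|f\|_{X(0,\infty)}.
\]
\end{itemize}
The optimal constants are comparable, uniformly in $X$ and $Y$.
\end{theorem}

Throughout, $q=d/(n-\alpha)$. By Fubini's theorem, (iii) holds for $X=L^1$ and $Y=L^{q,1}$.

\begin{theorem}[{\bf Sharpness}]\label{sharp}
Let $\A(D),h,\alpha,d$ be as in the first sentence of Theorem \ref{main}. If $d>n-\alpha$ and $\kappa=n$, or if $d=n-\alpha$ and $\kappa>\alpha$, then {\rm(i)} fails for $X=L^1$ and $Y=L^{q,1}$.
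\end{theorem}

\begin{corollary}[{\bf Meyers--Ziemer inequality}]\label{corMZ}
Let $n\ge2$. Every $\mathbb C$-elliptic operator is $(n-1)$-transversal and satisfies \eqref{MZ} for $u\in C_c^\infty(\rn,\R^\ell)$. If $k=1$, then \eqref{MZ} holds if and only if $\A(D)$ is $\mathbb C$-elliptic. If $n=2$, it holds if and only if $\A(D)$ is elliptic and canceling.
\end{corollary}

\begin{example}
The symmetric gradient $\mathcal E$, and its trace-free part for $n\ge3$, are $\mathbb C$-elliptic. Take $\alpha=1$, $d=n-1$ and $\sigma\ge0$. Fubini's theorem gives (iii) when both norms equal $\int_0^\infty f^*(s)(1+\log_+\frac1s)^\sigma ds$. Hence
\[
\|u\|_{L(\log L)^\sigma(\mu)}\le c\|\mathcal Eu\|_{L(\log L)^\sigma(\rn)}\qquad\text{for every }\mu\in\Fr_{n-1}.
\]
\end{example}

\begin{remark}\label{open}
The only case left undecided is $d=n-\alpha$, $\kappa=\alpha$, with (c) violated. For $\alpha=1$ this concerns strongly canceling operators that are not $(n-1)$-transversal, which requires $k\ge2$ and $n\ge3$. We do not know whether they satisfy \eqref{MZ}.

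The parity assumption in (c) cannot be dropped. In $\R^3$, the operator $(\operatorname{curl}\operatorname{curl},\nabla\operatorname{div})$ is elliptic and $1$-transversal. Take $h=0$, $X=Y=L^1$, $u=(0,0,U(x_1,x_2)\chi(\varepsilon x_3))$ with a cut-off $\chi$, and let $\mu$ be half the length measure on a vertical line. As $\varepsilon\to0$, (i) would give the false inequality $\|U\|_{L^\infty(\R^2)}\le c\|\Delta U\|_{L^1(\R^2)}$.
\end{remark}

The core of Theorem \ref{main} is the following estimate. No rank condition on $\LL(D)$ is needed.

\begin{theorem}[{\bf Potentials of constrained fields}]\label{pot}
Let $\alpha\in(0,n)$ be real, $n-\alpha\le d\le n$, and let $K$ be smooth outside the origin and homogeneous of degree $\alpha-n$. Assume that $\LL(D)$ satisfies {\rm(a)}, or {\rm(b)}, or
\begin{itemize}
\item[(c$'$)] $d=n-\alpha$ is an integer, $K$ is odd, and $\LL(D)$ is $d$-transversal.
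\end{itemize}
Then $\|K*F\|_{L^{q,1}(\mu)}\le c\|F\|_{L^1(\rn)}$ for all $\mu\in\Fr_d$ and all $F\in L^1\cap L^\infty$ with $\LL(D)F=0$.
\end{theorem}

\begin{theorem}[{\bf Dimension of constrained measures}]\label{dim}
Let a vector-valued Radon measure $F$ on an open set of $\rn$ be annihilated by a linear operator with constant coefficients, whose principal part $\LL(D)$ has index $\kappa$. Then $|F|\ll\HH^d$ for every $0<d<n-\kappa$.
\end{theorem}

The number $n-\kappa$ is the rectifiability dimension $\ell^*$ of \cite{ADHR}. It is optimal for homogeneous operators: if a subspace $H$ lies in $Z_e$, then $e$ times the surface measure of $H^\perp$ is annihilated by $\LL(D)$.

\section{A reverse H\"older inequality}\label{S:RH}

\begin{theorem}\label{RH}
Let $\kappa\ge1$ be an integer. Let $\mathcal P$ be a compact set of real homogeneous polynomials on $\rn$ of a fixed degree, none of which vanishes identically on a subspace of dimension $\kappa+1$. For each $s>\kappa$ there is $c$ such that
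\[
\|g\|_{L^2}\le cR^{s/2}\|g\|_{L^1}
\]
whenever $p\in\mathcal P$, $R\ge1$, $0\le g\in L^1(\rn)$ and $\supp\widehat g\subset(\{p=0\}+B_1)\cap B_R$.
\end{theorem}

\begin{proof}
We use induction on $n$. For $n\le\kappa$ the claim follows from Plancherel's theorem and $|\widehat g|\le\|g\|_{L^1}$. Let $n>\kappa$, fix $\sigma\in(\kappa,s)$, and write $x=(x',x_n)$. The induction hypothesis applies, with exponent $\sigma$, to the compact set $\mathcal P'$ of the restrictions to $\R^{n-1}$ of $p\circ O$, where $p\in\mathcal P$ and $O$ is orthogonal.

Let $L\ge3$, to be chosen later. By compactness there is $\varepsilon\in(0,1)$ such that, for all $p$ and $O$, some $p'\in\mathcal P'$ satisfies
\begin{equation}\label{near}
p(O\zeta)=0,\ \ |\zeta'|\le L+2,\ \ |\zeta_n|\le2L\varepsilon\quad\Longrightarrow\quad\dist(\zeta',\{p'=0\})\le1.
\end{equation}

\emph{Step 1: splitting the spectrum.} Since $p\not\equiv0$, each zero of $p$ lies in a set
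\[
\big\{P=0,\ \nabla P\ne0,\ \big|\nabla P/|\nabla P|-v\big|\le\varepsilon/(2M)\big\}.
\]
Here $P$ is $p$ or one of its derivatives, $v$ belongs to a fixed finite set of unit vectors, and $M$ is as in Theorem \ref{KP}. These sets are semialgebraic jointly in $\xi$ and the coefficients of $p$. Arcs in them have tangents orthogonal to $\nabla P$. By Theorem \ref{KP}, $\{p=0\}$ is therefore covered by at most $c_\varepsilon$ sets $Z$, on each of which $|v\cdot(\xi-\zeta)|\le\frac\varepsilon2|\xi-\zeta|$ for some $v$.

Accordingly, $g$ is a sum of at most $c_\varepsilon$ functions $f$ with disjoint spectra, each contained in some $(Z+B_1)\cap B_R$. Since $\|f\|_{L^2}^2=\int g\bar f$, it suffices to prove that
\begin{equation}\label{goalRH}
\int|f|g\le c_{L,\varepsilon}R^{s/2}\|f\|_{L^2}\|g\|_{L^1}.
\end{equation}
After a rotation, $v$ is the last coordinate vector. The spectrum of $|f|^2$ then lies in $\{|\xi_n|\le\varepsilon|\xi'|+4\}\cap B_{2R}$.

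\emph{Step 2: passing from one scale to the next.} Let $w$ and $\omega$ be standard weights on $\R^{n-1}$ and $\R$. Set $W_{a,b}(x)=w_a(x')\omega_b(x_n)$ and $U_{a,b}=|f|^2*W_{a,b}$. The function $U_{a,b}$ varies by a bounded factor on each set $\{|x'-z'|\le a,\ |x_n-z_n|\le b\}$. We claim that, if $a=\varepsilon b$ and $Lb\le1$, then
\begin{equation}\label{stepRH}
\int U_{a,b}^{1/2}g\le c_*L^{\sigma/2}\int U_{La,Lb}^{1/2}\,g,
\end{equation}
where $c_*$ is independent of $L$ and $\varepsilon$.

For $z\in\rn$, let $\gamma_z(x')=\int_\R g(x)W_{La,b}(x-z)\,dx_n$. A frequency $\xi'$ of $\gamma_z*w_a$ satisfies $|\xi'|\le1/a$. Moreover, it lies within $2/(La)$ of $\zeta'$ for some zero $\zeta$ of $p$ with $|\zeta_n|\le2/b$. By \eqref{near} and homogeneity, the spectrum of the nonnegative function $\gamma_z*w_a$ lies in $(\{p'=0\}+B_{3/(La)})\cap B_{1/a}$. The induction hypothesis, rescaled, gives
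\[
\|\gamma_z*w_a\|_{L^2}\lesssim L^{\sigma/2}(La)^{\frac{1-n}2}\|\gamma_z\|_{L^1}.
\]
The normalized characteristic function of $\{|x'|\le La,\,|x_n|\le b\}$ is $\lesssim W_{La,b}$. Hence the mean of $U_{a,b}^{1/2}g$ over the translate of this set by $z$ is
\[
\lesssim\int_{|x'-z'|\le2La}U_{a,b}(x',z_n)^{1/2}(\gamma_z*w_a)(x')\,dx'\lesssim L^{\sigma/2}U_{La,b}(z)^{1/2}\|\gamma_z\|_{L^1},
\]
by the Cauchy--Schwarz inequality. Integrate in $z$, and use Jensen's inequality together with $W_{La,b}*W_{La,b}\lesssim W_{La,b}$. This gives \eqref{stepRH} with $U_{La,b}$ on the right-hand side.

The frequencies of $U_{La,b}$ satisfy $|\xi_n|\le\varepsilon/(La)+4\le5/(Lb)$. So this function is reproduced by convolution in $x_n$ with a Schwartz function at scale $Lb$. Thus $U_{La,b}\lesssim U_{La,Lb}$, and \eqref{stepRH} follows.

\emph{Step 3: iteration.} Since $|f|^2$ has spectrum in $B_{2R}$, we have $|f|^2\lesssim U_{\varepsilon/R,1/R}$. Apply \eqref{stepRH} until $b>1/L$, which takes at most $\log R/\log L$ steps. At that point $U_{a,b}\le c_{L,\varepsilon}\|f\|_{L^2}^2$. Choosing $L$ so that $c_*L^{\sigma/2}\le L^{s/2}$ yields \eqref{goalRH}.
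\end{proof}

\section{Local masses and the non-borderline estimates}\label{S:mass}

In this section and the next, $F$ is a finite $\R^m$-valued measure with total variation $\|F\|$, and $\LL(D)F=0$. Distances between sets are taken in the maximum norm, and $E[t]$ is the closed $t$-neighborhood of $E$. Let $\D_j$ be the family of dyadic cubes of side $r_j=2^{-j}$. A cube $Q$ has side $r_Q$, center $x_Q$ and closed concentric dilates $tQ$.

Let $\varrho_j$ be the uniform probability density on $[-r_j/8,r_j/8]^n$. The infinite convolution $\phi_j=\varrho_j*\varrho_{j+1}*\cdots$ is smooth, even, and supported in $[-r_j/4,r_j/4]^n$. Set
\[
F_j=\phi_j*F,\qquad\delta_j=\varrho_j*|F_{j+1}|-|F_j|\ge0,\qquad\delta_j^*=\sum_{i\ge j}2^{j-i}\delta_i .
\]
By telescoping, $\sum_j\|\delta_j\|_{L^1}\le\|F\|$. Below, $\Phi$ stands either for $\Phi(v)=|v|$ or for $\Phi_e(v)=|v|-v\cdot e$, with $|e|=1$. In both cases $\Phi\ge0$ and
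\begin{equation}\label{mart}
\varrho_j*\Phi(F_{j+1})=\Phi(F_j)+\delta_j .
\end{equation}
For $Q\in\D_j$, define
\begin{gather*}
\Delta(Q)=\sum_{i\in\mathbb Z}2^{-|i-j|}\int\frac{\delta_i(y)\,dy}{(1+2^j|y-x_Q|)^{n+1}},\\
\m(Q)=\int_{3Q}|F_j|+\Delta(Q),\qquad\MM(Q)=\int_{17Q}|F_j|+\Delta(Q).
\end{gather*}
Then
\begin{equation}\label{sumD}
\sum_Q\Delta(Q)\lesssim\|F\|.
\end{equation}
Moreover, $\Delta(Q)\approx\Delta(Q')$ if $r_Q\approx r_{Q'}\gtrsim\dist(Q,Q')$.

\begin{lemma}\label{basic}
{\rm(i)} If $i\ge j$, then
\[
\int_E\Phi(F_j)\le\int_{E[r_j/4]}\Phi(F_i),\qquad\int_E\Phi(F_i)\le\int_{E[r_j/4]}\big(\Phi(F_j)+\delta_j+\dots+\delta_{i-1}\big).
\]
{\rm(ii)} If $|\zeta|\le1$, $\operatorname{Lip}\zeta\le L2^j$ with $L\ge1$, and $U=(\supp\zeta)[r_j/2]$, then
\[
\Big|\int\zeta\,dF\Big|\lesssim\int_U|F_j|+L\int_U\delta_j^*.
\]
{\rm(iii)} For $t\ge1$ and $Q\in\D_j$, there is $e$ such that $\int_{tQ}\Phi_e(F_j)\le c_t\Delta(Q)$.
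\end{lemma}

\begin{proof}
Part (i) follows by iterating \eqref{mart}. For (ii), let $i_0=j+\lceil\log_2L\rceil$ and write
\[
\int\zeta\,dF=\int\zeta F_{i_0}+\sum_{i\ge i_0}\int(\zeta-\varrho_i*\zeta)F_{i+1}.
\]
Then use $|\zeta-\varrho_i*\zeta|\lesssim L2^{j-i}$ and (i).

For (iii), take the largest $i$ with $r_i\ge16tr_j$, and let $\psi=\varrho_i*\dots*\varrho_{j-1}$. By symmetry in each coordinate, $\psi\ge2^{-n}\varrho_i$. By \eqref{mart}, $\int_Q(\psi*|F_j|-|F_i|)\le c_t\Delta(Q)$. Choose $z\in Q$ where the integrand does not exceed its mean, and $e$ with $F_i(z)=|F_i(z)|e$. The integrand at $z$ equals $\psi*\Phi_e(F_j)(z)$, which is at least $c_t^{-1}r_j^{-n}\int_{tQ}\Phi_e(F_j)$.
\end{proof}

Fix a smooth radial function $\theta_0$, supported in $B_{1/4}$ and equal to $1$ near $0$. Split the kernel of Theorem \ref{pot} as $K=\sum_jK_j$, where $K_j=K\,(\theta_0(2^j\cdot)-\theta_0(2^{j+1}\cdot))$. By Lemma \ref{basic}(ii),
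\begin{equation}\label{Kj}
|K_j*F|\lesssim r_j^{\alpha-n}\m(Q)\qquad\text{on }Q\in\D_j.
\end{equation}
For $Q\in\D_j$, set $\widetilde\m(Q)=\sum_{Q'\in\D_j}\m(Q')(1+2^j|x_Q-x_{Q'}|)^{-2n-1}$.

\begin{lemma}\label{onestep}
Let $s>\kappa$. There is $c_*$ such that, for all $J\ge1$ and $Q\in\D_j$,
\[
\Big(\sum_{P\in\D_{j+J},\,P\subset Q}\m(P)^2\Big)^{1/2}\le c_*2^{-J(n-s)/2}\,\widetilde\m(Q)+c_J\Delta(Q).
\]
\end{lemma}

\begin{proof}
By scaling and translation, let $Q=[0,1)^n$. Suppose that no $c_J$ works for some $J$. Then there is a sequence of fields for which the left-hand side equals $1$, $\Delta(Q)\to0$, and $\widetilde\m(Q)\le A:=2^{J(n-s)/2}/c_*$.

By Lemma \ref{basic}(i), a subsequence of $|F_J|$ converges locally weakly to a measure $g\ge0$ with $\int w\,dg\lesssim A$. Here $w$ is a standard weight, and the constant is independent of $J$. By Lemma \ref{basic}(i), (iii) and a diagonal argument, we may also assume that $F_J\to eg$ for some unit vector $e$. Hence $\LL(D)(eg)=0$ and $\supp\widehat g\subset Z_e$.

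Theorem \ref{RH}, with $\mathcal P=\{p_e:|e|=1\}$ and $R=2^J$, applies to $G=(wg)*w_{2^{-J}}$. Since $G\gtrsim2^{Jn}g(3P)$ on each $P$, we obtain
\[
1\le\sum_Pg(3P)^2\lesssim2^{-Jn}\|G\|_{L^2}^2\lesssim2^{-J(n-s)}A^2=c_*^{-2}.
\]
This is impossible if $c_*$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot} under {\rm(b)}]
Fix $s\in(\kappa,n-d)$, and let
\[
\vartheta(Q)=r_Q^{-d}\int\Big(1+\frac{|x-x_Q|}{r_Q}\Big)^{-n-1}d\mu(x)\lesssim1,\qquad\Sigma_j=\sum_{Q\in\D_j}\m(Q)\vartheta(Q)^{1/2}\lesssim\|F\|.
\]
The sum of $\vartheta(P)$ over the cubes $P\subset Q$ of side $2^{-J}r_Q$ is $\lesssim2^{Jd}\vartheta(Q)$. Also, $\vartheta(Q)\lesssim(1+2^j|x_Q-x_{Q'}|)^{n+1}\vartheta(Q')$ for $Q,Q'\in\D_j$. The Cauchy--Schwarz inequality and Lemma \ref{onestep} give
\begin{equation}\label{rec}
\Sigma_{j+J}\le c\,2^{-J(n-s-d)/2}\,\Sigma_j+c_J\sum_{Q\in\D_j}\Delta(Q).
\end{equation}
Fix $J$ so that the first coefficient is at most $\frac12$. Summing over finite ranges of $j$ and using \eqref{sumD}, we get $\sum_j\Sigma_j\lesssim\|F\|$. As $\mu(Q)r_Q^{-d}\lesssim\vartheta(Q)^{1/2}$, the claim follows from \eqref{Kj}.
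\end{proof}

\begin{proof}[Proof of Theorem \ref{pot} under {\rm(a)}]
Fix $s\in(\kappa,n)$ and $1<p<\min\{2,q\}$. Let $N_j\lesssim\|F\|$ be the $\ell^p$ norm of $(\m(Q))_{Q\in\D_j}$. By Lemma \ref{basic}(i), the $\ell^1$ norm of the sequence in Lemma \ref{onestep} is at most $c\,\widetilde\m(Q)+c_J\Delta(Q)$. H\"older's inequality between $\ell^1$ and $\ell^2$ then gives $N_{j+J}\le\frac12N_j+c_J\sum_{\D_j}\Delta(Q)$ for large $J$. Hence $\sum_jN_j\lesssim\|F\|$.

Let $v\ge0$ satisfy $v_\mu^*(t)\le t^{-1/q'}$. The integral of $v\,d\mu$ over any $i$ cubes of $\D_j$ is $\lesssim(ir_j^d)^{1/q}=i^{1/q}r_j^{n-\alpha}$. So the sequence $(r_j^{\alpha-n}\int_Qv\,d\mu)_{Q\in\D_j}$ is bounded in $\ell^{q',\infty}\subset\ell^{p'}$. By \eqref{Kj}, $\int|K*F|v\,d\mu\lesssim\sum_jN_j$, and we conclude by duality.
\end{proof}

\section{The borderline estimate}\label{S:crit}

Assume (c$'$) throughout this section. A \emph{tree} $\T$ with root $R\in\D_{j_0}$ is a finite family of dyadic subcubes of $R$ which contains, along with any $Q$, all dyadic cubes between $Q$ and $R$. Write $\T_Q=\{P\in\T:P\subset Q\}$ and $\Delta(\T)=\sum_{Q\in\T}\Delta(Q)$.

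For $j\ge j_0$, let $T_j$ be the union of the cubes in $\T\cap\D_j$, and set
\[
C_j=T_j[5r_j]\setminus T_{j+1}[r_j/2],\qquad\nu_j=\one_{C_j}(|F_j|+\delta_j^*).
\]
Choose $0\le\chi_j\le1$, equal to $1$ on $T_j[3r_j]$ and supported in $T_j[4r_j]$, with $|\nabla^i\chi_j|\lesssim r_j^{-i}$. Set $\sigma_j=\chi_j-\chi_{j+1}\ge0$. All points at distance less than $r_j$ from $\supp\sigma_j\cup\supp\nabla\chi_j$ belong to $C_j$.

A finite family $\SS$ of dyadic subcubes of $R$ is \emph{separated} if $\dist(S,S')\ge5r_S$ whenever $S,S'\in\SS$ and $r_{S'}<r_S$. If $\T$ is the smallest tree containing $\SS$, then, for $S\in\SS\cap\D_j$,
\begin{equation}\label{sep}
3S\subset C_j\qquad\text{and}\qquad\sigma_j=1\ \text{ on }5S.
\end{equation}

\begin{lemma}\label{collar}
For every tree,
\[
\sum_j\int_{C_j}\Phi(F_j)\lesssim\int_{15R}\Phi(F_{j_0})+\Delta(\T).
\]
In particular, $\sum_j\int\nu_j\lesssim\MM(R)+\Delta(\T)$. The same bound holds for $\sum_{S\in\SS}\m(S)$ if $\SS\subset\T$ is separated.
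\end{lemma}

\begin{proof}
Let $\lambda$ be the continuous function equal to $1$ on $[0,\frac14]$, to $0$ on $[7,\infty)$, and affine in between. Set $\eta_j=\lambda(2^j\dist(\cdot,T_j))$. At a given point, let $t=2^j\dist(\cdot,T_j)$ and $t'=2^j\dist(\cdot,T_{j+1})\ge t$. Then $\varrho_j*\eta_j\ge\lambda(t+\frac18)$ and $\eta_{j+1}=\lambda(2t')$.

If $t'\le\frac18$, then $\lambda(t+\frac18)=1$. Otherwise $2t'\ge t+\frac18$. On $C_j[r_j/8]$ we have $t<6$ and $2t'\ge t+\frac38$. Therefore $\varrho_j*\eta_j\ge\eta_{j+1}+c\one_{C_j[r_j/8]}$, and \eqref{mart} yields
\[
\int\eta_j(\Phi(F_j)+\delta_j)\ge\int\eta_{j+1}\Phi(F_{j+1})+c\int_{C_j}\Phi(F_j).
\]
Now sum over $j$. The last assertion follows from \eqref{sep}, applied to the smallest tree containing $\SS$.
\end{proof}

The next lemma is the only place where transversality is used.

\begin{lemma}[{\bf Non-concentration}]\label{NC}
There is $c_0>0$ with the following property. For each dyadic cube $R$ there is a ball $\mathcal V$ of radius $c_0$ in the Grassmannian of $d$-planes such that
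\[
\sum_{S\in\SS}\m(S)\le\tau\MM(R)+c_\tau\MM(R)\,r_R^{-d}\,\HH^d\Big(\pi_V\bigcup_{S\in\SS}S\Big)+c_\tau\Delta(\T)
\]
for all $\tau>0$, all $V\in\mathcal V$, and all separated families $\SS$. Here $\T$ is the smallest tree with root $R$ containing $\SS$.
\end{lemma}

\begin{proof}
Let $R\in\D_0$. Choose $e$ with $\int_{17R}\Phi_e(F_0)\lesssim\Delta(R)$, by Lemma \ref{basic}(iii). Let $N$ be the degree of $p_e$. By transversality and compactness, there is a ball $\mathcal V$, with radius independent of $e$, such that $p_e(\xi)\gtrsim|\xi|^N$ for $\xi\in V\in\mathcal V$.

Let $s$ be a large integer. Put $I=\MM(R)+c_s\Delta(\T)$, where $c_s$ may be enlarged finitely many times, and
\[
g=\sum_{j\ge0}\sigma_j|F_{j+2s}|,\qquad g_0=\chi_0|F_{2s}|.
\]
Lemmas \ref{basic}(i) and \ref{collar}, and the identity $F_{2s}=\varrho_{2s}*F_{2s+1}$, give
\begin{gather}
\|g\|_{L^1}+\|g_0\|_{L^1}\lesssim I,\qquad\|g_0\|_{L^\infty}\lesssim2^{2sn}I,\label{gg}\\
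\sum_j\int\sigma_j\Phi_e(F_{j+2s})+\int\chi_0\Phi_e(F_{2s})\le c_s\Delta(\T).\label{ge}
\end{gather}

\emph{Step 1: an approximate equation.} We claim that, for every smooth $\varphi$ with $|\nabla^N\varphi|\le1$,
\begin{equation}\label{approx}
\Big|\int(g-g_0)\,p_e(D)\varphi\Big|\lesssim2^{-s}I.
\end{equation}
Let $\psi\in C_c^\infty((-\frac12,\frac12)^n)$ reproduce by convolution the polynomials of degree less than $N$. Set $\psi_j=2^{jn}\psi(2^j\cdot)$ and
\[
\Psi_j=\phi_{j+2s}+\psi_{j+s}-\psi_{j+s}*\phi_{j+2s}.
\]
Then $\Psi_j$ reproduces the same polynomials, is supported in $[-r_{j+s},r_{j+s}]^n$, and satisfies $\|\Psi_j-\phi_{j+2s}\|_{L^1}\lesssim2^{-s}$. By Taylor's formula,
\begin{equation}\label{tay}
|\nabla^{N-i}(\Psi_j*\varphi-\varphi)|\lesssim r_{j+s}^i\qquad\text{for }0\le i\le N.
\end{equation}

Let $\mathcal B=\LL^T(D)\LL(D)$ and $H=\mathcal B(e\varphi)$, so that $|H|\lesssim1$ and $e\cdot H=p_e(D)\varphi$. The function $\widetilde\varphi=\sum_{j\ge1}\chi_j(\Psi_j-\Psi_{j-1})*\varphi$ is smooth and compactly supported. Hence $\int\mathcal B(e\widetilde\varphi)\cdot dF=0$. The Leibniz rule and summation by parts give
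\[
\mathcal B(e\widetilde\varphi)=\sum_{j\ge0}\sigma_j\,\Psi_j*H-\chi_0\,\Psi_0*H+\sum_{j\ge1}\zeta_j,
\]
where $\zeta_j$ collects the terms with derivatives of $\chi_j$.

Consider the functions $\zeta_j$ and $\sigma_j\,\Psi_j*H-\phi_{j+2s}*(\sigma_jH)$. By \eqref{tay} and the properties of $\Psi_j$, they are $O(2^{-s})$ and have Lipschitz constant at most $c_s2^j$. They are supported within $r_j/4$ of $\supp\sigma_j\cup\supp\nabla\chi_j$. By Lemmas \ref{basic}(ii) and \ref{collar}, their integrals against $F$ add up to $O(2^{-s}I)$. The term with $\chi_0$ is treated in the same way. Thus
\[
\Big|\int\Big(\sum_j\sigma_jF_{j+2s}-\chi_0F_{2s}\Big)\cdot H\Big|\lesssim2^{-s}I.
\]
Since $|v-|v|e|=\sqrt{2|v|\Phi_e(v)}\le2^{-s}|v|+2^s\Phi_e(v)$, the claim follows from \eqref{gg} and \eqref{ge}.

\emph{Step 2: projection.} Let $V\in\mathcal V$, and let $w$ be the integral of $g-g_0$ along the fibers of $\pi_V$. Apply \eqref{approx} to functions of $\pi_Vx$. By the Hahn--Banach theorem, $p_e(D)w=\sum_{|\beta|=N}\partial^\beta E_\beta$ on $V$, for measures $E_\beta$ of total mass $\lesssim\epsilon:=2^{-s}I$.

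Since $p_e$ is elliptic on $V$, we have $|\widehat w|\lesssim\epsilon$, and so $|\int w|\lesssim\epsilon$. The weak type estimate for Mihlin multipliers gives $\HH^d(\{|w|>t\})\lesssim\epsilon/t$. The negative part $w_-$ is supported in a ball of bounded radius, and $w_-\lesssim2^{2sn}I$ by \eqref{gg}, because $g\ge0$. Integrating its distribution function, we find $\int w_-\lesssim s\epsilon$. Hence $\|w\|_{L^1}\lesssim s2^{-s}I$.

By \eqref{sep} and Lemma \ref{basic}(i),
\[
\sum_S\m(S)\lesssim\int_{\bigcup5S}g+\Delta(\T)\lesssim s2^{-s}I+2^{2sn}I\,\HH^d\Big(\pi_V\bigcup5S\Big)+\Delta(\T).
\]
The last measure is bounded, and by Vitali's covering lemma it is $\lesssim\HH^d(\pi_V\bigcup S)$. It remains to choose $s$ large.
\end{proof}

For a family $\T$ of dyadic cubes, write $K_\T F=\sum_j\sum_{Q\in\T\cap\D_j}\one_Q\,K_j*F$.

\begin{lemma}[{\bf Trees of comparable densities}]\label{bal}
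For each $\Lambda\ge1$ there is $\eta\in(0,\frac12)$ with the following property. Let $\lambda>0$, and let $\T$ be a tree with root $R$ such that, for all $Q\in\T$,
\begin{equation}\label{hyp}
\lambda r_Q^d\le\m(Q)\le\MM(Q)\le\Lambda\lambda r_Q^d,\qquad\sum_{Q\subset P\subset R}\Delta(P)r_P^{-d}\le\eta\lambda .
\end{equation}
Then
\begin{equation}\label{carl}
\Delta(\T_Q)\lesssim\eta\Lambda\lambda r_Q^d\qquad\text{for }Q\in\T,
\end{equation}
and $\|K_\T F\|_{L^2(\mu)}\le c_\Lambda\lambda r_R^{d/2}$ for all $\mu\in\Fr_d$.
\end{lemma}

\begin{proof}
\emph{Step 1: proof of \eqref{carl}.} Let $\nu=\sum\nu_i$ be associated with the tree $\T_Q$, and let $P\in\T_Q\cap\D_j$. We have $F=\sum_{i\ge j}\sigma_iF$ on $P[3r_j]$. Hence Lemma \ref{basic}(ii) gives $|F_j|\lesssim r_j^{-n}\int_{5P}\nu$ on $3P$. By \eqref{hyp}, $\lambda r_P^d\le2\int_{3P}|F_j|\lesssim\int_{5P}\nu$.

Next, $\sum_{P\in\T_Q}\Delta(P)r_P^{-d}\one_{5P}\lesssim\eta\lambda$. Indeed, all cubes contributing at a given point are near ancestors, of the same size, of a smallest contributing cube. By Lemma \ref{collar},
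\[
\Delta(\T_Q)\lesssim\eta\int\nu\lesssim\eta\big(\MM(Q)+\Delta(\T_Q)\big).
\]
This proves \eqref{carl} for small $\eta$.

\emph{Step 2: a set with big projections.} Go through $\T$ in order of increasing size. \emph{Select} $Q$ if the strictly smaller selected cubes $P\subset13Q$ satisfy $\sum r_P^d\le r_Q^d$. Let $E$ be the union of the closed $d$-dimensional faces of the selected cubes and of a $d$-plane containing a face of $R$.

Any family of selected cubes has a separated subfamily carrying at least half of its sum $\sum r_P^d$. To see this, choose the subfamily greedily in order of decreasing size. Each discarded cube then lies in $13S$ for a larger chosen cube $S$, and the selection rule applies to $S$.

By \eqref{hyp}, \eqref{carl} and Lemma \ref{collar}, the selected cubes in any dyadic cube $Q$ therefore satisfy $\sum r_P^d\le c_\Lambda r_Q^d$. The faces of larger cubes lie in the $d$-skeleton of the dyadic grid of side $r_Q$. Hence $\HH^d(E\cap B_r(x))\le c_\Lambda r^d$ for all $x$ and $r$.

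Conversely, let $Q\in\T$. By the selection rule, one of the $13^n$ dyadic cubes $Q'\subset13Q$ of side $r_Q$ contains a separated family $\SS$ of selected cubes with $\sum r_S^d\ge c_1r_Q^d$, where $c_1=13^{-n}/2$. Then $Q'\in\T$ and $\sum\m(S)\ge c_1\lambda r_Q^d$. Apply Lemma \ref{NC} in $Q'$ with $\tau=c_1/(4\Lambda)$. By \eqref{carl}, its last term is at most $\frac{c_1}4\lambda r_Q^d$ if $\eta$ is small, depending on $\Lambda$. The projection of a cube onto a $d$-plane is covered by the projections of its $d$-faces, since each nonempty fiber has an extreme point. We conclude that
\begin{equation}\label{big}
\HH^d(\pi_V(E\cap13Q))\ge c_\Lambda^{-1}r_Q^d
\end{equation}
for all $V$ in a ball of radius $c_0$.

The set $E$ thus satisfies the assumptions of Theorem \ref{OD}, with constants depending only on $\Lambda$. Indeed, for a point on a face of a selected cube $P$, use that face if $r\lesssim r_P$, use \eqref{big} for an ancestor of $P$ if $r_P\ll r\lesssim r_R$, and use the $d$-plane if $r\gg r_R$. For points of the $d$-plane the lower bound is clear.

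\emph{Step 3: the singular integral.} From now on constants may depend on $\Lambda$, and $\nu_i,\sigma_i$ refer to $\T$. For $Q\in\D_j$ and $i\ge j\ge j_0$, the set $C_i\cap Q$ is covered by the sets $C_i$ of the trees $\T_{Q'}$, where $Q'\in\T\cap\D_j$ and $\dist(Q,Q')\le5r_j$. By Lemma \ref{collar} and \eqref{carl},
\begin{equation}\label{locnu}
\sum_{i\ge j}\int_Q\nu_i\lesssim\lambda r_j^d.
\end{equation}
Set $\widetilde F=\sum_i\phi_i*(\sigma_iF)$. By Lemma \ref{basic}(ii), the $i$-th summand at $y$ is $\lesssim r_i^{-n}\int_{\{y\}[r_i]}\nu_i$. Together with \eqref{locnu} and $d<n$, this shows that
\begin{equation}\label{growth}
\|\widetilde F\|_{L^1}\lesssim\lambda r_R^d,\qquad\int_{B_r(x)}|\widetilde F|\lesssim\lambda r^d\quad\text{for all $x$ and $r$.}
\end{equation}
Theorem \ref{OD}, with $\nu$ a multiple of $\lambda^{-1}|\widetilde F|\,dx$, gives $\int_E(K_*\widetilde F)^2d\HH^d\lesssim\lambda^2r_R^d$.

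Let $x\in R$, and let $Q$ be the smallest cube of $\T$ containing $x$. Then $K_\T\widetilde F(x)$ is a smooth truncation of the singular integral, between the scales $r_Q$ and $r_R$. By \eqref{growth}, $|K_\T\widetilde F(x)|\lesssim\lambda+K_*\widetilde F(z)$ for all $z\in13Q$. Averaging over $E\cap13Q$ and using \eqref{big}, we get
\[
|K_\T\widetilde F(x)|\lesssim\lambda+\sup_{r>0}r^{-d}\int_{E\cap B_r(x)}K_*\widetilde F\,d\HH^d.
\]
This maximal operator maps $L^1(E)$ into $L^{1,\infty}(\mu)$ by Vitali's lemma, and it is bounded on $L^\infty$. It therefore maps $L^2(E)$ into $L^2(\mu)$. Hence $\|K_\T\widetilde F\|_{L^2(\mu)}\lesssim\lambda r_R^{d/2}$.

Finally, let $x\in Q\in\T\cap\D_j$. The summands of $\widetilde F$ with $i<j$ vanish on the support of $K_j(x-\cdot)$, and $F=\sum_{i\ge j}\sigma_iF$ there. By Lemma \ref{basic}(ii),
\begin{align*}
|K_j*(F-\widetilde F)(x)|&=\Big|\sum_{i\ge j}\int(K_j-\phi_i*K_j)(x-y)\sigma_i(y)\,dF(y)\Big|\\
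&\lesssim r_j^{-d}\sum_{i\ge j}2^{j-i}\int_{3Q}\nu_i=:a(Q).
\end{align*}
By \eqref{locnu}, $\sum_{P\in\T_Q}a(P)r_P^d\lesssim\lambda r_Q^d$. Consequently,
\[
\int\Big(\sum_{Q\in\T}a(Q)\one_Q\Big)^2d\mu\le2\sum_{Q\in\T}a(Q)\sum_{P\in\T_Q}a(P)\mu(P)\lesssim\lambda^2r_R^d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot} under {\rm(c$'$)}]
By Fatou's lemma, it suffices to bound $\int|\sum_{j=j_1}^{j_2}K_j*F|\,d\mu$ uniformly in $j_1\le j_2$. We partition the cubes of these generations into trees.

Set $\theta(Q)=\m(Q)r_Q^{-d}$. Let $\MM^*(Q)$ be the maximum of $\MM(Q')$ over the dyadic cubes $Q'$ of side $r_Q$ with $\dist(Q,Q')<5r_Q$. Denote by $Q^{(i)}$ the $i$-th ancestor of $Q$. Lemma \ref{basic}(i) gives
\begin{equation}\label{anc}
\m(Q)\lesssim\m(Q^{(1)}),\qquad\MM^*(Q)\lesssim\MM(Q^{(1)}),\qquad\MM^*(Q)\lesssim\m(Q^{(5)}).
\end{equation}
Fix $D$ so large that $\MM^*(Q)>D\m(Q)$ implies $\theta(Q)\le\frac12\theta(Q^{(5)})$. The parameters $\tau,M,\gamma,\varepsilon,\eta$ will be chosen in this order, with $\gamma\le\frac12$ and $\varepsilon\le1$. Constants without subscripts do not depend on them, whereas $C$ may depend on all of them. Define
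\[
\beta(Q)=\mu(Q)r_Q^{-d}\lesssim1,\qquad B(Q)=\MM(Q)\beta(Q)^\gamma.
\]
For each cube $R$ we construct a tree $\T=\T(R)$ with root $R$ such that
\begin{equation}\label{two}
\int|K_\T F|\,d\mu\le CB(R),\qquad\sum_{Q\in\mathcal N}B(Q)\le\tfrac12B(R)+C\Delta(\T).
\end{equation}
Here $\mathcal N$ is the family of the maximal dyadic subcubes of $R$, of generation at most $j_2$, that are not in $\T$.

This suffices. Start from all cubes in $\D_{j_1}$, for which $\sum B\lesssim\|F\|$, and iterate with the cubes of $\mathcal N$ as new roots. The sum of $B$ over all roots is finite, as there are finitely many generations. By \eqref{two} and \eqref{sumD} it is at most $C\|F\|$, and the theorem follows.

\emph{Construction.} Set $\lambda_0=\MM(R)r_R^{-d}$ and $\lambda=\varepsilon\lambda_0$. If $\Delta(R)\ge\eta\lambda r_R^d$, take $\T=\{R\}$; then \eqref{two} follows from \eqref{Kj} and \eqref{anc}. Assume the contrary.

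Call $Q\subset R$ \emph{light} if $\theta(P)<\lambda$ for some dyadic $P$ with $Q\subset P\subset R$, and \emph{heavy} otherwise. We build $\T$ one generation at a time, up to generation $j_2$. The \emph{candidates} are the children of the cubes last added. A candidate $Q$ is a \emph{trigger} if one of the following holds:
\begin{itemize}
\item[(I)] $Q$ is heavy and $\theta(Q)>M\lambda_0$;
\item[(II)] $Q$ is heavy and $\sum_{Q\subset P\subset R}\Delta(P)r_P^{-d}>\eta\lambda$;
\item[(III)] $Q$ is light and $\MM^*(Q)\le D\m(Q)$.
\end{itemize}
The candidates at distance less than $5r_Q$ from a trigger $Q$ of their own generation go to $\mathcal N$. The others join $\T$. In particular, the triggers form a separated family.

Let $Q\in\T$ be light, and lie $t$ generations below the largest light cube containing it. By \eqref{anc} and the choice of $D$,
\begin{equation}\label{light}
\theta(Q)\lesssim2^{-t/5}\lambda.
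\end{equation}
So, if $M$ is large, $\theta\le M\lambda_0$ on all of $\T$. By \eqref{anc}, every candidate satisfies
\begin{equation}\label{upper}
\MM^*(Q)\lesssim M\lambda_0r_Q^d.
\end{equation}
The heavy cubes of $\T$, if any, form a tree $\T'$ satisfying \eqref{hyp} with $\Lambda=cM/\varepsilon$. We take $\eta$ from Lemma \ref{bal}. That lemma, \eqref{Kj} and \eqref{light} yield
\[
\int|K_\T F|\,d\mu\le C\lambda_0r_R^{d/2}\mu(R)^{1/2}=C\MM(R)\beta(R)^{1/2}\le CB(R).
\]
This is the first inequality in \eqref{two}.

\emph{The new roots.} Suppose that a subfamily $\mathcal N'\subset\mathcal N$ satisfies
\begin{equation}\label{ab}
\sum_{Q\in\mathcal N'}\MM(Q)\le a\MM(R)+C\Delta(\T),\qquad\MM(Q)\le b\lambda_0r_Q^d\ \text{ on }\mathcal N',
\end{equation}
where $b\le C$. The cubes of $\mathcal N$ are disjoint. Hence H\"older's and Young's inequalities give
\begin{equation}\label{hold}
\sum_{\mathcal N'}B(Q)\le\Big(\sum_{\mathcal N'}\MM(Q)\Big)^{1-\gamma}\big(b\lambda_0\mu(R)\big)^\gamma\le\big(a^{1-\gamma}b^\gamma+\tfrac1{20}\big)B(R)+C\Delta(\T).
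\end{equation}
We apply this to the cubes removed by each type of trigger. Note that a trigger $Q$ removes at most $11^n$ cubes, each with $\MM\le\MM^*(Q)$, and that $\Delta(Q)\lesssim\Delta(Q^{(1)})$.

For type (I), the projection of the union of the triggers has measure $\lesssim\sum r_Q^d\le(M\lambda_0)^{-1}\sum\m(Q)$. If $M$ is large, depending on $\tau$, the corresponding term in Lemma \ref{NC} can be absorbed. This gives $\sum\m(Q)\le2\tau\MM(R)+C\Delta(\T)$. By \eqref{upper}, $\MM^*(Q)\lesssim\m(Q)$. Thus \eqref{ab} holds with $a=c\tau$ and $b=cM$. Choose $\tau$ so that $a^{1/2}\le\frac1{20}$, then $M$, and then $\gamma$ so that $b^\gamma\le2$. It follows that $a^{1-\gamma}b^\gamma\le\frac1{10}$.

For type (III), either $\theta(Q)<\lambda$ or the parent of $Q$ is light. By \eqref{light} and \eqref{anc}, $\MM^*(Q)\le D\m(Q)\lesssim\lambda r_Q^d$. By Lemma \ref{collar}, \eqref{ab} holds with $a=c$ and $b=c\varepsilon$. Choose $\varepsilon$ so that $a^{1-\gamma}b^\gamma\le\frac1{10}$.

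For type (II), $\MM^*(Q)\le C\m(Q)$ by \eqref{upper}, and
\[
\sum_Q\m(Q)\le\frac1{\eta\lambda}\sum_P\Delta(P)r_P^{-d}\sum_{Q\subset P}\m(Q).
\]
Here $Q$ ranges over the triggers of type (II), and $P$ over these triggers and $\T'$. The inner sum is at most $C\lambda r_P^d$, by Lemma \ref{collar}, \eqref{carl} and \eqref{upper}. Hence \eqref{ab} holds with $a=0$ and $b=cM$.

Adding the three instances of \eqref{hold} gives the second inequality in \eqref{two}.
\end{proof}

\section{Proofs of the main results}

Let $\A(D)$ be elliptic. Let $K$ be the kernel of the multiplier
\[
\nabla^h\big(\A^T(D)\A(D)\big)^{-1}\A^T(D).
\]
It is smooth outside the origin, homogeneous of degree $\alpha-n$, and odd if $\alpha$ is odd. So Theorem \ref{pot} applies to $K$ under each of (a), (b), (c). Set $\beta=1-\alpha/n$, so that $d/(nq)=\beta$.

\begin{lemma}[{\bf A rearrangement estimate}]\label{rearr}
Under the assumptions of Theorem \ref{main}, let $\mu\in\Fr_d$ and $F\in L^{n/\alpha,1}(\rn,\R^m)$, with $\LL(D)F=0$. Then, for $\tau>0$,
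\[
\int_0^\tau s^{-1/q'}(K*F)_\mu^*(s)\,ds\lesssim\int_0^\tau s^{-1/q'}\int_{s^{n/d}}^\infty r^{-\beta}F^*(r)\,dr\,ds.
\]
\end{lemma}

\begin{proof}
Let $t=\tau^{n/d}$. The right-hand side equals $qI$, where
\[
I=\int_0^tF^*(r)\,dr+t^\beta\int_t^\infty r^{-\beta}F^*(r)\,dr.
\]
Let $P$ be the Calder\'on--Zygmund operator whose symbol is the orthogonal projection onto $\A(\xi)[\R^\ell]$. Then $PF=F$ and $\LL(D)P=0$.

The function $G=F\one_{\{|F|>F^*(t)\}}$ satisfies $\|G\|_{L^1}+t^\beta\|F-G\|_{L^{n/\alpha,1}}\lesssim I$. Let $b$ be the bad part of its Calder\'on--Zygmund decomposition at height $I/t$, and let $\Omega$ be the union of the doubled cubes. Then $|\Omega|\lesssim t$ and $\|G-b\|_{L^{n/\alpha,1}}\lesssim t^{-\beta}I$.

Write $F=F^1+F^2$, with $F^1=Pb$ and $F^2=P(F-b)$. Then $t^\beta\|F^2\|_{L^{n/\alpha,1}}\lesssim I$. H\"ormander's condition gives $\int_{\rn\setminus\Omega}|F^1|\lesssim I$, while $\int_\Omega|F^1|\le\int_\Omega(|F|+|F^2|)\lesssim I$.

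By Theorem \ref{pot}, $\|K*F^1*\rho_i\|_{L^{q,1}(\mu)}\lesssim I$. By H\"older's inequality in Lorentz spaces, $\|K*F^2*\rho_i\|_{L^\infty}\lesssim t^{-\beta}I=\tau^{-1/q}I$. This proves the claim for $K*F*\rho_i$. Since $K*F$ is continuous, Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i)$\Rightarrow$(ii) holds because $|\A(D)u|\lesssim|\nabla^ku|$.

(ii)$\Rightarrow$(iii). By monotone convergence, we may assume that $f$ is bounded and has compact support in $(0,\infty)$. Let $f_i$ be its mean over $(2^{in},2^{(i+1)n})$. Take $\varphi\in C_c^\infty(B_2)$ equal to $x_1^h/h!$ on $B_{3/2}$. Let $u$ have first component $\sum_if_i2^{ik}\varphi(2^{-i}x)$ and all other components zero.

Since $h<k$, the $k$-th gradients of the summands have disjoint supports. Averaging and dilation operators are bounded on $X$, so $\|\nabla^ku\|_{X(\rn)}\lesssim\|f\|_{X(0,\infty)}$. On the set $G=\bigcup_i\{2^i<|x|<\frac32\,2^i\}$ we have
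\[
|\nabla^hu(x)|\gtrsim\int_{|x|^n}^\infty r^{-\beta}f(r)\,dr.
\]
For small $c$, the measure $\mu=c|x|^{d-n}\one_G\,dx$ belongs to $\Fr_d$, and $\mu(B_r(0))\approx r^d$. Thus (ii) and the boundedness of dilations on $Y$ give (iii).

(iii)$\Rightarrow$(i). Let $u\in V_h^{\A}X$ and $F=\A(D)u$. By (iii), $\int_1^\infty r^{-\beta}F^*\,dr<\infty$, so $F\in L^1+L^{n/\alpha,1}$. Hence $K*F$ is the sum of a function in $L^{1/\beta,\infty}$ and a continuous function vanishing at infinity. The difference $\nabla^hu-K*F$ is annihilated by the elliptic operator $\det(\A^T(D)\A(D))$, and the means of its modulus over large annuli tend to $0$. It is therefore a polynomial, and in fact zero.

Mollification maps $F$ into $L^{n/\alpha,1}$ and does not increase its norm in $X$. By Fatou's property, it suffices to estimate $v=K*F$ for $F$ as in Lemma \ref{rearr}.

Let $g\ge0$ be non-increasing, with $\|g\|_{Y'(0,\infty)}\le1$. Define
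\[
\varphi(r)=r^{-\beta}\int_0^{r^{d/n}}g(s)\,ds,\qquad\overline\varphi(r)=\sup_{r'\ge r}\varphi(r'),\qquad\psi(s)=\sup_{\sigma\ge s}\sigma^{1/q'}g(\sigma).
\]
By (iii) and duality, $\|\varphi\|_{X'(0,\infty)}\le c_3$. Since $\varphi\ge\varphi(r)/2$ on $[r,2r]$, we have $\overline\varphi\le2\varphi^*$ almost everywhere.

For $\tau=r^{d/n}$ and $s<\tau$, the monotonicity of $g$ gives
\[
\psi(s)\le\overline\varphi(r)+2\int_{s/2}^\tau\sigma^{-1/q}g(\sigma)\,d\sigma,\qquad\text{whence}\qquad r^{-\beta}\int_0^{\tau}s^{-1/q'}\psi(s)\,ds\lesssim\overline\varphi(r).
\]
The function $\psi$ is non-increasing, and $g(s)\le s^{-1/q'}\psi(s)$. Lemma \ref{rearr}, Hardy's lemma and Fubini's theorem yield
\begin{align*}
\int_0^\infty v_\mu^*\,g\,ds&\lesssim\int_0^\infty s^{-1/q'}\psi(s)\int_{s^{n/d}}^\infty r^{-\beta}F^*(r)\,dr\,ds\\
&\lesssim\int_0^\infty F^*\,\overline\varphi\,dr\lesssim c_3\|F\|_{X(\rn)}.
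\end{align*}
Taking the supremum over $g$ proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
In the first case let $H=\rn$. In the second, let $H$ be a subspace of dimension $\alpha+1$ contained in some $Z_e$. The restriction of $\A(D)$ to functions on $H$ is elliptic and not canceling. By the theorem of Bousquet and Van Schaftingen \cite{BVS}, cancellation is necessary for the Hardy inequality
\[
\int_H|x|^{-\alpha}|\nabla^hU|\,dx\le c\int_H|\A(D)U|\,dx,\qquad U\in C_c^\infty(H,\R^\ell).
\]
But (i) would imply this inequality. In the first case, take $\mu=c|x|^{d-n}dx$ and note that $|x|^{n-\alpha-d}\in L^{q',\infty}(\mu)$. In the second, take $\mu=c|\pi_Hx|^{-\alpha}dx$ and $u=U(\pi_Hx)\chi(\varepsilon\pi_{H^\perp}x)$ with a cut-off $\chi$, and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMZ}]
Let $\A(D)$ be $\mathbb C$-elliptic and $e\ne0$. The condition $e\in\A(\zeta)[\mathbb C^\ell]$ defines a complex projective variety. On it, the solution $v(\zeta)$ of $\A(\zeta)v=e$ is regular and homogeneous of degree $-k$.

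Suppose that an irreducible component has more than one point. Pick a linear form $l$ which vanishes at one of its points, but not on the whole component. The regular function $l^kv$ is constant on the component, and so it is zero. This contradicts $v\ne0$. Hence $Z_e$ is a finite union of lines, and some hyperplane meets it only at $0$. Thus $\A(D)$ is $(n-1)$-transversal.

If $n=2$, every elliptic canceling operator is $1$-transversal by definition. In both situations Theorem \ref{main}(c), with $X=Y=L^1$, gives \eqref{MZ}. The converse assertions follow from \cite[Proposition 1.3 and Theorem 1.4]{GRV}. These state that \eqref{MZ} for the area measures of hyperplanes forces ellipticity and strong cancellation, and forces $\mathbb C$-ellipticity if $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
After multiplication by a cut-off function, $F$ is a finite measure on $\rn$ with $\LL(D)F=\sum\partial^\beta G_\beta$. Here the $G_\beta$ are finite measures, and $|\beta|$ is less than the order of $\LL(D)$.

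Lemma \ref{basic} does not use the constraint. Lemma \ref{onestep} remains true for $j\ge0$ if the term
\[
c_J2^{-j}\sum_\beta\int(1+2^j|y-x_Q|)^{-n-1}\,d|G_\beta|(y)
\]
is added to its right-hand side. Indeed, in its proof the rescaled lower order terms then tend to zero. The additional terms are summable over all cubes with $j\ge0$. Hence \eqref{rec} still gives $\sum_{j\ge0}\Sigma_j<\infty$ for each $\mu\in\Fr_d$.

Let $E$ be compact, with $\HH^d(E)=0$. Choose finite covers $\mathcal C_i$ of $E$ by disjoint dyadic cubes such that
\[
\sum_{Q\in\mathcal C_1}r_Q^d\le1,\qquad\sum_{Q\in\mathcal C_{i+1}}r_Q^d\le2^{-d}\min_{Q\in\mathcal C_i}r_Q^d.
\]
By merging cubes, we may also assume that $\sum_{Q\in\mathcal C_i,\,Q\subset P}r_Q^d\le r_P^d$ for every dyadic cube $P$. Then a multiple of $\mu=\sum_i\sum_{Q\in\mathcal C_i}r_Q^{d-n}\one_Q\,dx$ belongs to $\Fr_d$, and $\vartheta(Q)\gtrsim1$ for all these cubes. Consequently, $\sum_{Q\in\mathcal C_i}\m(Q)\to0$ as $i\to\infty$.

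Fix $i$, and let $j_i$ be the first generation occurring in $\mathcal C_i$. Let $U_j$ be the union of the sets $Q[r_Q/2+r_j/4]$ over all $Q\in\mathcal C_i$ with $r_Q\ge r_j$. By \eqref{mart},
\[
\int_{U_{j+1}}|F_{j+1}|\le\int_{U_j}|F_j|+\|\delta_j\|_{L^1}+\sum_{Q\in\mathcal C_i\cap\D_{j+1}}\m(Q).
\]
For large $j$, the sets $U_j$ contain a fixed neighborhood of $E$. Therefore
\[
|F|(E)\le\sum_{Q\in\mathcal C_i}\m(Q)+\sum_{j\ge j_i}\|\delta_j\|_{L^1}.
\]
Letting $i\to\infty$ gives $|F|(E)=0$, and inner regularity completes the proof.
\end{proof}

\end{document}
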